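\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Av}{Av}

\title{The mean-field limit for heavy-tailed and diluted spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We consider even $K$-spin glasses and random $K$-SAT formulas whose interactions are confined to the edges of a fixed regular hypergraph. When the codegrees are small compared with the degree, we prove that the free energy is asymptotically that of the mean-field model, at every temperature. In particular, the heavy-tailed and bond-diluted Edwards--Anderson models have the L\'evy and Viana--Bray free energies as their infinite-dimensional limits.
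\end{abstract}
\maketitle

\section{Introduction}

A mean-field spin glass is meant to describe a short-range system in which each spin has many possible partners. We ask whether this is true of the diluted model of Viana and Bray \cite{VB} and the heavy-tailed model of Cizeau and Bouchaud \cite{CB}. In these models each spin keeps a bounded number of strong bonds, so the local fields do not become Gaussian and all multi-overlaps enter the free energy. For diluted models the question goes back to Franz and Toninelli \cite{FT2}. They treated pair interactions with a positive definite Kac kernel, and obtained only one of the two inequalities for multi-spin interactions. Here we prove the mean-field limit for arbitrary regular geometries with small codegrees.

Fix $K\ge2$. A \emph{host} is a $D$-regular $K$-uniform hypergraph $G$ on a set $V$ of $N$ vertices. Let $\delta(G)$ be the largest number of edges containing two given distinct vertices, divided by $D$. We have $\delta(G)\to0$ along complete hypergraphs, along all simple regular graphs of growing degree, and along the hypergraphs of plaquettes of the tori $(\mathbb Z/L\mathbb Z)^d$ as $d\to\infty$, uniformly in $L\ge3$.

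Given independent copies $J_e$ of a symmetric random variable $J$, set
\[
H(\sigma)=\sum_{e\in G}J_e\prod_{i\in e}\sigma_i,\qquad
F(G,J)=\frac1N\E\log\sum_{\sigma\in\{\pm1\}^V}e^{H(\sigma)}.
\]
The inverse temperature is absorbed in $J$. We record the size of the couplings in the measure
\[
\Lambda_{G,J}(dx)=D\min(x^2,x)\,\P(|J|\in dx),\qquad x\in[0,\infty).
\]
Our main result is that this measure alone determines the limit.

\begin{theorem}\label{t:main}
Let $K$ be even. Suppose that $\delta(G_n)\to0$ and that the measures $\Lambda_{G_n,J_n}$ are finite and converge weakly to a finite measure $\Lambda$. Then $F(G_n,J_n)$ and $N^{-1}\E\max_\sigma H(\sigma)$ converge to finite limits that depend only on $K$ and $\Lambda$.
\end{theorem}

Complete hypergraphs are hosts, so these limits are the mean-field ones. For $\beta>0$ and symmetric $\xi$, the hypothesis holds in the following cases.
\begin{enumerate}
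\item $J=\beta D^{-1/\alpha}\xi$, where $\alpha\in(1,2)$ and $\P(|\xi|\ge t)=C_0t^{-\alpha}$ for $t>1$. For $K=2$ the limit is the free energy whose existence was proved by Jagannath and Lopatto \cite{JL}.
\item $J=\beta\xi$ with probability $c/D$ and $J=0$ otherwise, where $\E|\xi|<\infty$. For $K=2$ the limit is the Viana--Bray free energy.
\item $J=\beta D^{-1/2}\xi$, where $\E\xi^2=1$. The limit is the Gaussian $K$-spin free energy. With $K=4$, this includes the $\mathbb Z_2$ lattice gauge glass as $d\to\infty$.
\end{enumerate}

The second result concerns satisfiability and holds for every $K\ge2$. Independently with probability $c/D$, put on each edge of $G$ the disjunction of its variables, with independent uniform negations. Let $U(\sigma)$ count the violated clauses.

\begin{theorem}\label{t:sat}
Fix $c,\beta>0$. As $\delta(G)\to0$, the quantities $N^{-1}\E\log\sum_\sigma e^{-\beta U(\sigma)}$ and $N^{-1}\E\min_\sigma U(\sigma)$ converge to their limits for uniformly random $K$-SAT with $cN/K$ clauses.
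\end{theorem}

We also give an application to the Linial--Meshulam complex $Y_d(n,p)$, which has $n$ vertices, a full $(d-1)$-skeleton, and each $d$-face with probability $p$. Put $c_d^*=-(1-t)^{-d}\log t$, where $t\in(0,1)$ solves $(d+1)(1-t)+(1+dt)\log t=0$. Linial and Peled \cite{LP} showed that $c_d^*/n$ is the threshold for the appearance of large real $d$-cycles, and left the case of finite fields open.

\begin{corollary}\label{c:hom}
Let $d\ge3$ be odd and $0<c<c_d^*$. With high probability, $H_d(Y_d(n,c/n);\mathbb F_2)$ is generated by boundaries of $(d+1)$-simplices.
\end{corollary}

The constant is sharp, since mod $2$ Betti numbers dominate real ones. We do not treat external fields or spin interactions of odd arity, and hence not even $d$ in the corollary. We obtain no rate of convergence.

The plan of the proof comes from \cite{JL}: pass to a sparse model, then interpolate, reading the sign of each step from the replica expansion of the logarithm as in \cite{BGT}. Used directly, that expansion compares two graphs only when the difference of their adjacency forms is semidefinite, which fails for the lattice and the complete graph. We apply it instead to a single spin, where it shows that a one-site functional is concave. Two interpolations then squeeze the free energy of any host against a variational quantity in which the host does not appear. Both rest on the concentration of multi-overlaps in a cut norm attached to the host. This is Proposition~\ref{p:conc}, the main new step.

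\subsection*{Previous work}
For Gaussian couplings, Franz and Toninelli proved the Kac limit under a positivity assumption \cite{FT1}. The convergence of the Gaussian Edwards--Anderson free energy to the Sherrington--Kirkpatrick one was proved recently, also with an external field; see \cite{EA1,EA2} and the references there. Thus case (3) with $K=2$ is not new. To our knowledge, those works do not cover cases (1) and (2), or Theorem~\ref{t:sat}. On the complete hypergraph, the M\'ezard--Parisi formula for diluted even-spin models and $K$-SAT is proved in \cite{Pan}, and for even arity in \cite{OAI}. We do not use it. The L\'evy model is studied further in \cite{CKS}.

Several ideas below are borrowed. The upper bound adapts Mourrat's contact point argument \cite{Mou}, and the lower bound is a version of the Aizenman--Sims--Starr scheme \cite{ASS}. Their combination with concavity of a one-site functional follows the work of Chen, Issa and Mourrat on Gaussian multi-species models \cite{CIM}. Our tree expansion is the replica expansion for Ruelle cascades \cite{Rue}, and our perturbation is in the tradition of \cite{GG}. Averaging over branching levels with a martingale energy bound is an idea from \cite{OAI}. The use of gradients of low complexity comes from \cite{CD}.

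\subsection*{Outline}
Section~\ref{s:red} reduces both theorems to a statement about a sparse model. Section~\ref{s:sparse} derives that statement from two bounds, which are proved by interpolation in Section~\ref{s:int}. Section~\ref{s:conc} proves the concentration estimate that they require, and Section~\ref{s:hom} proves Corollary~\ref{c:hom}.

\subsection*{Notation}
Products of vectors are coordinatewise, and $\langle\cdot,\cdot\rangle$ is the Euclidean inner product. Constants $C$ may depend on $K$ and on the measure $\mu$ below. They never depend on the host, and they depend on the number of levels $k$ only where stated.

\section{Reduction to a Sparse Model}\label{s:red}

\subsection{The sparse model}
It costs nothing to allow weights. A \emph{weighted host} $G$ is the law of a random $K$-subset $e\subset V$ with $\P(v\in e)=K/N$ for all $v$. We set $\delta(G)=\max_{v\ne j}\P(j\in e\mid v\in e)$. A host becomes a weighted host by choosing $e$ uniformly.

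Let $\mu$ be a measure of total mass $c\in(0,\infty)$ with compact support in $[0,1)$. Let $\phi$ be one of the functions
\begin{equation}\label{e:phi}
\phi(t)=t\quad(K\text{ even}),\qquad \phi(t)=\tfrac12(1+t)\quad(K\text{ arbitrary}).
\end{equation}
A \emph{clause} consists of a copy of $e$, a number $b$ with law $\mu/c$, and uniform signs $(\eps_i)_{i\in e}$, all independent. Its weight is $1-b\prod_{i\in e}\phi(\eps_i\sigma_i)$. Take a Poisson number of independent clauses, with mean $cN/K$. Let $Z$ be the average over $\sigma$ of the product of their weights, and put $f(G)=N^{-1}\E\log Z$.

\begin{theorem}\label{t:sparse}
There is a number $f_*=f_*(K,\phi,\mu)$ such that $f(G)\to f_*$ as $\delta(G)\to0$.
\end{theorem}

In particular, this gives the Kac limit for diluted even-spin models, with no positive definiteness assumption on the kernel.

\subsection{Proofs of Theorems \ref{t:main} and \ref{t:sat}}
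Weak couplings are discarded in \cite{JL}. They need not be negligible here, so we replace them by a few stronger ones.

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $\sigma_e=\prod_{i\in e}\sigma_i$. Since $e^{J\sigma_e}=\cosh J\,(1+\sigma_e\tanh J)$,
\[
F(G,J)=\log2+\frac1K\int\frac{\log\cosh x}{\min(x^2,x)}\,\Lambda_{G,J}(dx)+\bar F(G,J),
\]
where $\bar F$ is defined like $f$, with one weight $1+\sigma_e\tanh J_e$ on each edge. The integrand extends to a bounded continuous function, so the integral converges. For $|q|\le1$ put
\[
v_q(x)=\frac{\log(1-q^2\tanh^2x)}{2\min(x^2,x)},\qquad v_q(0)=-q^2/2.
\]
This function is jointly continuous and bounded by $1$. Hence $\int v_q\,d\Lambda_{G_n,J_n}\to\int v_q\,d\Lambda$ uniformly in $q$. Given $\eta>0$, we may also choose a nonzero, finitely supported measure $\Lambda'$ on $(0,\infty)$ with $\sup_q|\int v_q\,d(\Lambda-\Lambda')|\le\eta$. Let $\mu$ be the image of $\Lambda'(dx)/\min(x^2,x)$ under $\tanh$, and let $\phi(t)=t$.

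One edge at a time, replace the original weight by a Poisson$(c/D)$ number of clauses on that edge. Let $q$ be the Gibbs average of $\sigma_e$ in the current system with nothing on $e$. By symmetry of $J$, inserting the original weight changes the log-partition function by $D^{-1}\int v_q\,d\Lambda_{G,J}$ in conditional expectation. Inserting the clauses changes it by $D^{-1}\int v_q\,d\Lambda'+O(D^{-2})$. There are $ND/K$ edges and $D\ge1/\delta(G)$, so
\[
\limsup_n|\bar F(G_n,J_n)-f(G_n)|\le\eta.
\]
By Theorem~\ref{t:sparse}, all limit points of $\bar F(G_n,J_n)$ lie within $\eta$ of a number determined by $K$, $\Lambda$ and $\eta$. Letting $\eta\to0$ proves the first claim. For the second, apply the first to $\beta J_n$, and note that $\beta^{-1}F(G,\beta J)$ is within $\beta^{-1}\log2$ of $N^{-1}\E\max H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sat}]
Take $\phi(t)=(1+t)/2$, and let $\mu$ have mass $c$ at $1-e^{-\beta}$. Replacing the Bernoulli number of clauses on each edge by a Poisson number changes the free energy by $O(1/D)$. Apply Theorem~\ref{t:sparse} to $G$ and to the complete hypergraph, and then let $\beta\to\infty$ as above.
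\end{proof}

\section{Free Energy of the Sparse Model}\label{s:sparse}

\subsection{Cascades}
Fix an integer $k\ge3$ and set $\zeta_l=l/k$. A \emph{cascade} is a random sequence $\omega=(\omega_1,\dots,\omega_k)$ with values in standard Borel spaces and an arbitrary joint law $\Q$. Let $\cF_l=\sigma(\omega_1,\dots,\omega_l)$, with $\cF_0$ trivial. A component of $\omega_l$ is said to have \emph{level} $l$. Independent cascades are combined level by level. For a function $H(\omega)$ define
\[
R_k(H)=H,\qquad R_{l-1}(H)=\zeta_l^{-1}\log\E\big[e^{\zeta_lR_l(H)}\,\big|\,\cF_{l-1}\big],
\]
and set $\cR(H)=R_0(H)$ and $\cD(H)=k(e^{\cR(H)/k}-1)$. Every $H$ that we use is dominated by an $\cF_1$-measurable variable with all exponential moments. The \emph{tilted law} $\Q^H$ has density $\prod_{l=1}^k e^{\zeta_l(R_l-R_{l-1})}$ with respect to $\Q$. The following facts are obtained directly from the recursion.
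\begin{enumerate}
\item[(R1)] $R_l^{\Q}(H+H')=R_l^{\Q}(H)+R_l^{\Q^H}(H')$, and $(\Q^H)^{H'}=\Q^{H+H'}$. For functions of independent cascades, $\cR$ is additive and the tilted law is a product.
\item[(R2)] $R_l$ is monotone and commutes with the addition of constants. By Jensen's inequality, $\cR(H)\ge k\log\E e^{H/k}\ge\E H$. If $|H|\le\alpha\le2$, then $R_l(H)=\E[H|\cF_l]+O_k(\alpha^2)$.
\item[(R3)] $e^{\cR(H)/k}=\E e^{R_1(H)/k}$, and tilting commutes with conditioning on an event in $\cF_1$.
\item[(R4)] Suppose that $H$ contains a Poisson$(\lambda)$ number of terms, this number having level $1$, and that each term is built in the same way from its own copy of an auxiliary cascade. If $H'$ is one further term, then $\partial_\lambda\cR(H)=\cD_{\Q^H}(H')$, with the new copy independent. This follows from (R1) and (R3).
\end{enumerate}

\subsection{The tree expansion}
A \emph{tree} is either a single leaf, of level $k$, or a list $\tau=(l;\tau_1,\dots,\tau_p)$, where $p\ge2$, $l\ge1$, and the $\tau_j$ are trees of level greater than $l$. In the second case $\tau$ has level $l$. Write $|\tau|$ for the number of leaves. A leaf has weight $a=1$, and
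\[
a(\tau)=a_{l,p}\prod_{j=1}^pa(\tau_j),\qquad a_{l,p}=\frac1{p!}\prod_{i=1}^{p-1}(i\zeta_{l+1}-\zeta_l).
\]
The factor with $i=1$ equals $1/k$, so $0\le a_{l,p}\le1/k$ for $p\ge2$.

Under $\E_\tau$, each leaf $\ell$ carries a path $\omega^\ell$ with law $\Q$. The paths below a node of level $l$ share their first $l$ coordinates, and continue conditionally independently in its different children. A \emph{field} is a $[-1,1]$-valued function $y$ on some cascade. Put
\[
y^\tau=\prod_\ell y(\omega^\ell),\qquad m_\tau(y)=\E_\tau y^\tau .
\]
We regard $m(y)$ as a function on trees. A product of independent fields is a field, and $m$ is multiplicative under such products.

\begin{lemma}\label{l:tree}
We have $\sum_{|\tau|=r}a(\tau)\le1/r$. If $|w|\le\vartheta<1$ with $\vartheta$ being $\cF_1$-measurable, then
\[
\cD\big(\log(1-w)\big)=-\sum_\tau a(\tau)\,m_\tau(w),
\]
and the series converges absolutely.
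\end{lemma}

\begin{proof}
Put $g_l=(1-e^{\zeta_lR_l})/\zeta_l$, so that $g_k=w$ and $\cD=-\E g_1$. With $x=\E[g_{l+1}|\cF_l]$, the recursion reads
\[
g_l=\zeta_l^{-1}\big(1-(1-\zeta_{l+1}x)^{\zeta_l/\zeta_{l+1}}\big)=x+\sum_{p\ge2}a_{l,p}x^p.
\]
By downward induction, $g_l$ is the sum of $a(\tau)\E_\tau[w^\tau|\cF_l]$ over trees of level at least $l$. All coefficients are nonnegative, and taking $w=\vartheta$ gives
\[
\sum_\tau a(\tau)\vartheta^{|\tau|}=k\big(1-(1-\vartheta)^{1/k}\big)\le k .
\]
This justifies the rearrangements. The coefficient of $\vartheta^r$ in the middle expression is at most $1/r$.
\end{proof}

For a bounded function $m$ on trees, set
\[
\Sigma(m)=\sum_\tau a(\tau)\,m_\tau\int b^{|\tau|}\,\mu(db).
\]
Trees with $r$ leaves have total weight at most $Ce^{-r/C}$ in this sum, uniformly in $k$. If $w$ is a field and $b$ is an independent level $1$ variable with law $\mu/c$, Lemma~\ref{l:tree} gives
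\begin{equation}\label{e:add}
c\,\cD\big(\log(1-bw)\big)=-\Sigma(m(w)),\qquad c\,\cR\big(\log(1-bw)\big)=-\Sigma(m(w))+O(1/k).
\end{equation}

\subsection{The one-site functional}
Let $\nu=\sum_y\nu_y\delta_y$ be a finite nonnegative combination of fields. Put $|\nu|=\sum_y\nu_y$ and $m(\nu)=\sum_y\nu_ym(y)$. Take a uniform spin $\sigma$ at level $k$. For each $y$, take a Poisson$(c\nu_y)$ number of terms
\begin{equation}\label{e:term}
\log\big(1-b\,\phi(\eps\sigma)\,y\big),
\end{equation}
each with its own independent $b$, $\eps$ and copy of $y$. The counts and the variables $b,\eps$ have level $1$. Let $\psi(\nu)$ be $\cR$ of the sum of these terms.

Under the tilted law, and with a fresh level $1$ sign $\eps$, the variable $\phi(\eps\sigma)$ is a field. We denote its tree moments by $\hat m(\nu)$. By (R4) and \eqref{e:add},
\begin{equation}\label{e:grad}
\partial_{\nu_y}\psi(\nu)=-\Sigma\big(\hat m(\nu)\,m(y)\big).
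\end{equation}

\begin{lemma}\label{l:concave}
For all $\nu,\nu'$, we have $\psi(\nu')+\Sigma(\hat m(\nu)m(\nu'))\le\psi(\nu)+\Sigma(\hat m(\nu)m(\nu))$.
\end{lemma}

\begin{proof}
By \eqref{e:grad}, it suffices to show that $\psi$ is midpoint concave. Let $A_\pm$ be the exponential of the sum of the terms when $\sigma=\pm1$. Put $A=(A_++A_-)/2$ and $\alpha=(A_+-A_-)/(A_++A_-)$. Since $\zeta_k=1$, we may average over $\sigma$ first, so $\psi(\nu)=\cR(\log A)$. Let $u_\tau=m_\tau(\alpha)$ under the law tilted by $\log A$. Define $A',\alpha',u'$ in the same way from an independent collection for $\nu'$.

The union of the two collections is a collection for $\nu+\nu'$. Reversing all signs $\eps$ in the second one preserves its law, and turns the average over $\sigma$ into
\[
\tfrac12(A_+A'_-+A_-A'_+)=AA'(1-\alpha\alpha').
\]
By (R1) and Lemma~\ref{l:tree},
\[
\psi(\nu+\nu')=\psi(\nu)+\psi(\nu')+k\log B(u,u'),\qquad B(u,u')=1-\frac1k\sum_\tau a(\tau)u_\tau u'_\tau .
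\]
The same identity shows that $B(u,u)$ and $B(u',u')$ are positive. As the weights $a(\tau)$ are nonnegative,
\[
B(u,u')\ge\tfrac12\big(B(u,u)+B(u',u')\big)\ge\sqrt{B(u,u)B(u',u')}.
\]
Therefore $2\psi(\nu+\nu')\ge\psi(2\nu)+\psi(2\nu')$.
\end{proof}

\subsection{Proof of Theorem \ref{t:sparse}}
Define
\[
\cP(\nu)=\psi(\nu)+\Sigma\big(\hat m(\nu)m(\nu)\big)-\frac1K\Sigma\big(\hat m(\nu)^K\big),\qquad \cP_k=\inf_\nu\cP(\nu).
\]
In both cases of \eqref{e:phi} we have $\hat m^K=|\hat m|^K$. In particular, $\cP_k\le\cP(0)\le0$.

From now on we assume $\delta(G)\le\delta_k$, where $\delta_k>0$ is given by Proposition~\ref{p:conc} below. We write $o(1)$ for a quantity that tends to $0$ as $k\to\infty$, uniformly over such weighted hosts. The next two bounds are proved in Section~\ref{s:int}.

\begin{proposition}\label{p:upper}
We have $f(G)\le\cP_k+o(1)$.
\end{proposition}

\begin{proposition}\label{p:lower}
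We have $f(G)\ge\cP_k-o(1)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:sparse}]
The number $\cP_k$ does not depend on $G$. Thus any two weighted hosts with $\delta\le\delta_k$ have free energies within $o(1)$ of each other. This is the Cauchy criterion for the claimed limit, which equals $\lim_k\cP_k$.
\end{proof}

\section{Interpolation}\label{s:int}

\subsection{The perturbation}
List the elements of $e$ in uniformly random order as $i_1,\dots,i_K$, and set
\[
T(z^1,\dots,z^K)=\E\prod_{j=1}^Kz^j_{i_j},\qquad
L_v(z^2,\dots,z^K)=\E\Big[\prod_{j=2}^Kz^j_{i_j}\,\Big|\,i_1=v\Big].
\]
Then $T$ is symmetric and equals $N^{-1}\langle z^1,L(z^2,\dots,z^K)\rangle$. We write $T(z)$ and $L(z)$ when all arguments equal $z$. The cut norm of the host is
\[
\|z\|_\square=\sup\big\{|T(z,z^2,\dots,z^K)|:z^j\in[-1,1]^V\big\}.
\]
Changing one argument at a time shows that, for $z,z'\in[-1,1]^V$,
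\begin{equation}\label{e:count}
|T(z)-T(z')|\le K\|z-z'\|_\square,\qquad \frac1N\sum_v|L_v(z)-L_v(z')|\le K\|z-z'\|_\square .
\end{equation}

Consider a cascade carrying a function $H$ and fields $x_i^+,x_i^-$ for $i\in V$. For a set $S$ of leaves of $\tau$, define the random vector
\[
X_i^S=\frac12\sum_{\eps=\pm}\prod_{\ell\in S}x_i^\eps(\omega^\ell).
\]
We write $X^\tau$ when $S$ contains all leaves.

A \emph{probe} is a finite list of independent uniform signs with assigned levels, together with a function $\pi_h$ of $x^+$, $x^-$ and these signs. It depends continuously on a parameter $h$ in a compact box. We give each site an independent copy of the signs and its own parameter $h_i$, and add $\sum_i\pi_{h_i}$ to $H$. We call $h=(h_i)$ \emph{optimal} if it maximizes $\cR(H+\sum_i\pi_{h_i})$.

\begin{proposition}\label{p:conc}
For each $k$ there are $\delta_k>0$ and a probe with $|\pi_h|\le1/k$ for which the following holds. If $\delta(G)\le\delta_k$ and $h$ is optimal, then under the tilted law, for every $r$,
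\[
\sum_{|\tau|=r}a(\tau)\sum_S\E_\tau\big\|X^S-\E_\tau X^S\big\|_\square\le C_r\,k^{-1/2}.
\]
The constant $C_r$ depends only on $r$. Neither the probe nor $\delta_k$ depends on the cascade, $H$, or the fields.
\end{proposition}

The proof is in Section~\ref{s:conc}. Under the tilted law, let $m_i$ be the function $\tau\mapsto\E_\tau X_i^\tau$. It is the moment function of the field $x_i^\eps$, where $\eps$ is a fresh level $1$ sign. We apply $T$ and $L$ to $m=(m_i)$ separately for each tree.

Suppose that $H$ contains a Poisson$(\lambda cN/K)$ number of terms $\log(1-b\prod_{i\in e}x_i^{\eps_i})$, with all clause data at level $1$. Write $\Phi=\cR(H+\sum_i\pi_{h_i})$. By (R4), \eqref{e:add}, \eqref{e:count} and Proposition~\ref{p:conc}, at an optimal $h$,
\begin{equation}\label{e:edge}
\frac1N\partial_\lambda\Phi=-\frac1K\Sigma\big(\E_\tau T(X^\tau)\big)=-\frac1K\Sigma(T(m))+o(1).
\end{equation}

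We also use an elementary fact about maxima. If a family of smooth functions is uniformly Lipschitz and its supremum is attained, then the supremum is Lipschitz. At almost every point, its derivative equals that of any maximizing member.

\subsection{Proof of Proposition \ref{p:upper}}
Fix $\nu^*$ and put $m^*=\hat m(\nu^*)$. The weights in $\Sigma$ are summable. Hence there is a finite set $\mathcal Y$ of fields such that every field $y$ satisfies $\Sigma(|m(y)-m(y')|)\le1/k$ for some $y'\in\mathcal Y$.

Take independent uniform spins $\sigma_i$ at level $k$, and set $x_i^\eps=\phi(\eps\sigma_i)$. Let $H$ consist of the clauses at intensity $\lambda\in[0,1]$ and, at each site $i$, the one-site terms \eqref{e:term} for a combination $\nu_i$ supported on $\mathcal Y$. Define
\[
\Psi(\lambda)=\max_{(\nu_i),\,h}\Big\{\Phi(\lambda,(\nu_i),h)+\sum_i\Sigma\big(m^*m(\nu_i)\big)-\frac1k\sum_i|\nu_i|\Big\}.
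\]
At $\lambda=0$ the sites are independent, so Lemma~\ref{l:concave} bounds the first two terms together by $N[\psi(\nu^*)+\Sigma(m^*m(\nu^*))+1/k]$. Also $|\partial_\lambda\Phi|\le CN$. It follows that the maximum is attained for every $\lambda$, and that
\begin{equation}\label{e:ends}
\Psi(0)/N\le\psi(\nu^*)+\Sigma(m^*m(\nu^*))+1/k,\qquad \Psi(1)/N\ge f(G)-1/k.
\end{equation}
For the second inequality, take $\nu_i=0$ and use (R2).

At a maximizer, $h$ is optimal, and increasing any coordinate of $\nu_i$ does not increase the objective. By (R4), \eqref{e:add} and the choice of $\mathcal Y$, this gives
\begin{equation}\label{e:contact}
\Sigma\big(m_i\,m(y)\big)\ge\Sigma\big(m^*m(y)\big)-3/k\qquad\text{for every site $i$ and every field $y$.}
\end{equation}
Any product of the functions $m_j$ and $m^*$ is the moment function of a field. We may therefore use \eqref{e:contact} to replace the factors of $\prod_{i\in e}m_i$ by $m^*$ one at a time. This yields $\Sigma(T(m))\ge\Sigma((m^*)^K)-3K/k$. By \eqref{e:edge},
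\[
\Psi'(\lambda)/N\le-K^{-1}\Sigma\big((m^*)^K\big)+o(1)
\]
almost everywhere. Integrating and using \eqref{e:ends} gives $f(G)\le\cP(\nu^*)+o(1)$. The error is uniform in $\nu^*$, so the proposition follows. \qed

\subsection{Proof of Proposition \ref{p:lower}}
We thin out the sites while keeping the mean degree fixed. For $\rho\in(0,1]$, let $\chi_i$ be independent Bernoulli$(\rho)$ variables at level $1$, and set $x_i^\eps=\chi_i\phi(\eps\sigma_i)$. Let $H$ consist of the clauses at intensity $\lambda=\rho^{1-K}$. A clause that meets a site with $\chi_i=0$ has weight $1$. Let $Z_\rho$ be the average of $e^H$ over the spins, and put $f_\rho=N^{-1}\E\log Z_\rho$.

Fix $\rho_0\in(0,1/4)$. Each clause changes $\log Z_\rho$ by a bounded amount, so counting clauses gives
\begin{equation}\label{e:thin}
|f_{\rho_0}|+|f_{1-\rho_0}-f(G)|\le C_*\rho_0,
\end{equation}
with $C_*$ independent of $\rho_0$. In the rest of the proof $\rho\in[\rho_0,1-\rho_0]$, and the other constants and the errors $o(1)$ may depend on $\rho_0$.

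Put $\Psi(\rho)=\max_h\Phi(\rho,h)$. Without the probe, $\cR(H)=k\log\E Z_\rho^{1/k}$. Apply the bounded differences inequality to the Poisson process of clauses given $\chi$, and then to $\chi$. This gives $\log\E e^{t(\log Z_\rho-Nf_\rho)}\le CNt^2$ for $t\in[0,1]$. Hence
\begin{equation}\label{e:untilt}
|\Psi(\rho)/N-f_\rho|\le C/k .
\end{equation}

Fix $\rho$ and an optimal $h$, and let $\Q$ be the tilted law. Let $\psi_v$ be the value of $\Phi$ when $\chi_v$ is set to $1$, minus its value when $\chi_v$ is set to $0$. Let $y_v$ be the following field: choose $e$ at level $1$, conditioned to contain $v$, and multiply independent copies of the fields $x_j^{\eps}$ under $\Q$, for $j\in e\setminus\{v\}$. Put
\[
u_v=m_v/\rho,\qquad \nu_v=\rho^{1-K}\delta_{y_v},\qquad \hat m_v=\hat m(\nu_v).
\]
Then $m(\nu_v)=L_v(u)$.

\begin{lemma}\label{l:cavity}
We have $|\psi_v|\le C$. There are numbers $\eta_v$ with $N^{-1}\sum_v\eta_v=o(1)$ such that, for every field $y$,
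\[
|\psi_v-\psi(\nu_v)|\le\eta_v,\qquad \big|\Sigma\big((u_v-\hat m_v)\,m(y)\big)\big|\le\eta_v .
\]
\end{lemma}

\begin{proof}
Let $\Q^v$ be the tilted law of the system without $v$, its probe, and the clauses containing it. Let $H_v$ be the sum of the terms of those clauses when $\chi_v=1$. Their number $n$ is Poisson with mean $c\rho^{1-K}$. By (R1) and (R2),
\[
\psi_v=\cR_{\Q^v}(H_v)+O(1/k).
\]
Since $|H_v|\le Cn$, this shows $|\psi_v|\le C$. By (R3),
\begin{equation}\label{e:chi}
\Q(\chi_v=1)=\frac{\rho e^{\psi_v/k}}{1-\rho+\rho e^{\psi_v/k}}=\rho+O(1/k),\qquad \Q(\chi_v=0)\ge1/C.
\end{equation}
Given $\chi_v=0$, the rest of the system has law $\Q^v$. All paths of a tree share the variable $\chi_v$. Thus, for every $S$,
\begin{equation}\label{e:dv}
\E^v_\tau\big|L_v(X^S)-L_v(\E_\tau X^S)\big|\le Cd_v(\tau),\qquad
d_v(\tau):=\sum_{S'}\E_\tau\big|L_v(X^{S'})-L_v(\E_\tau X^{S'})\big|.
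\end{equation}

We compare $H_v$ under $\Q^v$ with the one-site model for $\nu_v$. We allow both to contain one extra term \eqref{e:term} with an arbitrary independent field $y$. In each model the $n$ terms have the form $\log(1-b_j\phi(\eps_j\sigma_v)Z_j)$. In the first, $Z_j$ is the product of the other $K-1$ literals of the clause. In the second, the $Z_j$ are independent copies of $y_v$.

Condition on $n$ and average over $\sigma_v$. The total weight is $2^{n+1}(1-w)$, where $0\le w\le\vartheta_n:=1-e^{-C(n+1)}$. The variable $w$ is affine in each $Z_j$, with coefficients that are independent of the $Z_j$ and bounded in terms of $n$. So $w^\tau$ is a linear combination of monomials $\prod_j\prod_{\ell\in S_j}Z_j(\omega^\ell)$. In the two models, such a monomial has expectation
\[
\E^v_\tau\prod_jL_v(X^{S_j})\qquad\text{and}\qquad\prod_jL_v(\E_\tau X^{S_j}),
\]
respectively. By \eqref{e:dv}, the two values of $m_\tau(w)$ differ by at most $C_{n,|\tau|}d_v(\tau)$. By (R3) and Lemma~\ref{l:tree}, the two values of $\cD$ therefore differ by at most
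\[
\eta'_v=\sum_n\P(n)\,2^{n+1}\sum_\tau a(\tau)\min\big\{\vartheta_n^{|\tau|},\,C_{n,|\tau|}d_v(\tau)\big\}.
\]
Both values of $\cR$ are bounded, so they differ by at most $C\eta_v'$. For fixed $n$ and $r=|\tau|$, the contribution to $N^{-1}\sum_v\eta_v'$ is $O(k^{-1/2})$, by \eqref{e:count} and Proposition~\ref{p:conc}. It is also at most $\P(n)2^{n+1}\vartheta_n^r/r$, which is summable uniformly in $\rho$ and $k$. Hence $N^{-1}\sum_v\eta'_v=o(1)$.

The comparison without the extra term gives the first estimate. For the second, subtract the two comparisons. By (R1) and \eqref{e:add}, the extra term adds $-c^{-1}\Sigma(\hat m_vm(y))+O(1/k)$ in the one-site model. In the other model, restore the probe at $v$, at a cost $O(1/k)$. The increment is then computed under $\Q(\,\cdot\mid\chi_v=1)$. Since $X_v^\tau$ vanishes when $\chi_v=0$, it equals
\[
-c^{-1}\Sigma\big(m_vm(y)\big)/\Q(\chi_v=1)+O(1/k).
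\]
By \eqref{e:chi}, we may take $\eta_v=C(\eta'_v+1/k)$.
\end{proof}

We now differentiate in $\rho$. By (R3), the law of $\chi_v$ contributes
\[
\frac{k(e^{\psi_v/k}-1)}{1-\rho+\rho e^{\psi_v/k}}=\psi_v+O(1/k).
\]
The intensity $\lambda=\rho^{1-K}$ contributes through \eqref{e:edge}. So for almost every $\rho$,
\[
\frac{\Psi'(\rho)}N=\frac1N\sum_v\psi(\nu_v)+\frac{K-1}K\,\Sigma(T(u))+o(1).
\]
Note that $N^{-1}\sum_v\Sigma(\hat m_vm(\nu_v))=\Sigma(T(\hat m,u,\dots,u))$. Any product of fewer than $K$ of the functions $u_j$ and $\hat m_j$ is a bounded multiple of the moment function of a field. Lemma~\ref{l:cavity} therefore lets us replace each argument $u$ of $T$ by $\hat m$, with error $o(1)$. We obtain
\[
\frac{\Psi'(\rho)}N=\frac1N\sum_v\cP(\nu_v)+\frac1K\,\Sigma\Big(\frac1N\sum_v\hat m_v^K-T(\hat m)\Big)+o(1).
\]
By the arithmetic--geometric mean inequality, $T(\hat m)\le N^{-1}\sum_v|\hat m_v|^K=N^{-1}\sum_v\hat m_v^K$ for every tree. Thus $\Psi'(\rho)/N\ge\cP_k-o(1)$.

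Integrate over $[\rho_0,1-\rho_0]$, and use \eqref{e:thin}, \eqref{e:untilt} and $\cP_k\le0$. This gives $f(G)\ge\cP_k-C_*\rho_0-o(1)$. As $\rho_0$ is arbitrary, the proposition follows. \qed

\section{Concentration of Multi-overlaps}\label{s:conc}

In this section we prove Proposition~\ref{p:conc}. Expectations refer to the tilted law, and $A_l$ denotes $\E[A|\cF_l]$. The coordinates of a vector are written $A(i)$.

\subsection{Two lemmas}
The first lemma contains our only use of the codegree assumption in this section.

\begin{lemma}\label{l:net}
Let $\eta>0$. If $\delta(G)$ is small enough in terms of $\eta$ and $K$, there is a set $\cN=-\cN\subset[-1,1]^V$ with $\log|\cN|\le\eta N$ such that, for all $z\in[-2,2]^V$,
\[
\|z\|_\square\le\|z\|_*+2\eta,\qquad\text{where }\ \|z\|_*=N^{-1}\max_{w\in\cN}\langle z,w\rangle .
\]
\end{lemma}

\begin{proof}
Fix $z^2,\dots,z^K\in[-1,1]^V$, and let $B$ contain each site independently with probability $p$. For $i\in B$, let $\tilde z^j(i)$ be $p^{-1}$ times an independent sign with mean $z^j(i)$. For $i\notin B$, set $\tilde z^j(i)=0$. Then $L_v(\tilde z^2,\dots,\tilde z^K)$ has mean $L_v(z^2,\dots,z^K)$. Two independent edges through $v$ meet elsewhere with probability at most $K\delta(G)$, so its variance is at most $K\delta(G)p^{-2K}$.

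By Markov's inequality, some outcome has $|B|\le3pN$ and average absolute error over $v$ at most $3(K\delta(G))^{1/2}p^{-K}$. Let $\cN$ consist of the vectors $L(\tilde z^2,\dots,\tilde z^K)$, truncated to $[-1,1]$, over all $B$ with $|B|\le3pN$ and all choices of signs. For small $p$ there are at most $e^{\eta N}$ of them. Now take $\delta(G)$ so small that the error is at most $\eta$.
\end{proof}

The second lemma is an integration by parts. For $1\le t\le k$, define
\begin{equation}\label{e:Gamma}
\Gamma_t(A)=A-\frac1k\sum_{u=t}^{k-1}A_u=\zeta_tA+\frac1k\sum_{u=t}^{k-1}(A-A_u).
\end{equation}

\begin{lemma}\label{l:ibp}
Let $\xi$ be a level $t$ sign that is uniform and independent of everything else before tilting. Suppose that we tilt by $H^0+\xi A$, where $H^0$ and $A$ do not depend on $\xi$, and $|A|\le\alpha\le1$. If a bounded variable $W$ and the events of a $\sigma$-algebra $\cG$ do not depend on $\xi$, then
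\[
\E[\xi W|\cG]=\E[\Gamma_t(A)W|\cG]+O_k\big(\alpha^2\|W\|_\infty\big).
\]
\end{lemma}

\begin{proof}
Let $\Delta_u$ be the change in $R_u$ when $\xi$ is reversed. It is zero for $u<t$. For $u\ge t$, (R1) and (R2) give $\Delta_u=-2\xi A_u+O_k(\alpha^2)$. So reversing $\xi$ multiplies the tilted density by $e^\Delta$, where
\[
\Delta=\sum_{u\ge t}\zeta_u(\Delta_u-\Delta_{u-1})=-2\xi\,\Gamma_t(A)+O_k(\alpha^2).
\]
Hence $\E[\xi W|\cG]=-\E[\xi We^\Delta|\cG]$, and so $\E[\xi W|\cG]=\frac12\E[\xi W(1-e^\Delta)|\cG]$. Expanding the exponential completes the proof.
\end{proof}

\subsection{Construction of the probe}
Define finite families of formal expressions by
\begin{gather*}
\cE_k=\{1,x^+,x^-\},\qquad \cE_{k-1}=\{Y_{k-1}:Y\in\cE_k\},\\
\cE_{t-1}=\{(Y'Y'')_{t-1}:Y',Y''\in\cE_t\}\qquad(2\le t\le k-1).
\end{gather*}
Evaluated at every site, an expression in $\cE_l$ gives an $\cF_l$-measurable vector in $[-1,1]^V$. Each family contains $1$, so $Y\in\cE_l$ implies $Y_t\in\cE_t$ for $1\le t\le l$.

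We build the probe by adding finitely many terms in order. Each step may prescribe a positive upper bound for the sum of the sup norms of all later terms. The initial bound is $1/k$.

\emph{Step 1.} For each $Y\in\cE_l$ we construct an \emph{estimator} $O$. This is a bounded function of $x^\pm$ and the signs of the probe such that, at every site and under the final tilted law,
\begin{equation}\label{e:est}
|O_l-Y|\le1/k .
\end{equation}
For $l=k$ and $l=k-1$, take $O$ to be $1$, $x^+$ or $x^-$. Now let $Y=(Y'Y'')_{t-1}$, and let $O',O''$ be the estimators of $Y',Y''$. Introduce new signs $\xi$ at level $t$ and $\xi'$ at level $t+1$. Add the term $\gamma(\xi+\xi')O''$, and put
\[
O=k\gamma^{-1}(\xi'-\xi)O'.
\]
If the later terms have total sup norm at most $\gamma^2$, then the coefficients of $\xi$ and of $\xi'$ in the final Hamiltonian are both $\gamma O''+O(\gamma^2)$. Since $\Gamma_{t+1}(A)-\Gamma_t(A)=A_t/k$, Lemma~\ref{l:ibp} gives
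\[
O_{t-1}=(O'O''_t)_{t-1}+O(\gamma)=(O'_tO''_t)_{t-1}+O(\gamma).
\]
The implied constants depend only on $k$, $\|O'\|_\infty$ and $\|O''\|_\infty$. Choose $\gamma$ so small that this error is at most $3^{-k}/k$ and all earlier bounds are respected with room to spare. In passing from level $t$ to level $t-1$, the error in \eqref{e:est} is at most tripled and then increased by $3^{-k}/k$. This proves \eqref{e:est}.

\emph{Step 2.} For each estimator $O$ and each $t\in\{2,\dots,k\}$, introduce a new sign $\theta$ at level $t$, and add $\gamma\theta O$. No other term and no estimator involves $\theta$. By Lemma~\ref{l:ibp}, we can choose $\gamma$ so small that
\begin{equation}\label{e:theta}
\big|\gamma^{-1}\E[\theta W|\cG]-\E[\Gamma_t(O)W|\cG]\big|\le k^{-2}
\end{equation}
whenever $|W|\le1$ and neither $W$ nor $\cG$ depends on $\theta$.

\emph{Step 3.} For each estimator $O$, add $hO-Mh^2$, with its own parameter $|h|\le\|O\|_\infty/M$. We take $M$ large enough to respect all earlier bounds. The derivative of $\cR$ in such a parameter is $\E O-2Mh$, which points inward on the boundary of the box and outside it. An optimal $h$ therefore maximizes $\cR$ over all real parameters, and satisfies $2Mh=\E O$.

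The probe depends only on $k$. We apply Lemma~\ref{l:net} with a number $\eta\le1/k$ that will be chosen small in terms of the probe. This determines $\delta_k$.

\subsection{Concentration of the expressions}
For a bounded random vector $U$, put
\[
\|U\|=\frac1N\sum_i\E|U(i)|,\qquad
\kappa_s(U)=\E\max_{z\in\{\pm1\}^V}\E\big[\,\|z(U-U_s)\|_*\,\big|\,\cF_s\big].
\]
By convexity, the maximum is unchanged if $z$ ranges over $[-1,1]^V$. We have $|\kappa_s(U)-\kappa_s(U')|\le2\|U-U'\|$. By Jensen's inequality, $\kappa_s(U_l)\le\kappa_s(U)$ for $l\ge s$.

\begin{lemma}\label{l:kappa}
If $\eta$ is small enough and $h$ is optimal, then for every $Y\in\cE_l$,
\[
\kappa_0(Y)\le3/k,\qquad \kappa_s(Y)\le\|Y_{s+1}-Y_s\|+7/k\quad(1\le s<l).
\]
\end{lemma}

\begin{proof}
Let $O$ be the estimator of $Y$. By \eqref{e:est}, $\kappa_s(Y)\le\kappa_s(O)+2/k$ for $0\le s<l$.

First let $s=0$. Optimality and (R1) give $\cR_\Q(\langle g,O\rangle)\le\langle g,\E O\rangle+M|g|^2$ for all $g\in\mathbb R^V$, where $\Q$ is the tilted law. By (R2),
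\[
\log\E e^{\langle g,O-\E O\rangle}\le kM|g|^2 .
\]
The maximal inequality for sub-Gaussian variables gives $\kappa_0(O)\le2\sqrt{kM\eta}$. This is at most $1/k$ for small $\eta$.

Now let $s\ge1$ and $t=s+1$. Let $z$ be an $\cF_s$-measurable maximizer in the definition of $\kappa_s(O)$. Consider the $\cF_s$-measurable convex function
\[
\Theta(U)=\max_{w\in z\cN}\langle U-O_s,w\rangle ,
\]
and let $W$ attain the maximum for $U=O$, with a fixed rule for ties. Then $\E\langle O-O_s,W\rangle=N\kappa_s(O)$. For $u\ge t$, since $W$ is a subgradient of $\Theta$ at $O$,
\[
\E\langle O-O_u,W\rangle\ge\E[\Theta(O)-\Theta(O_u)]\ge0
\]
by Jensen's inequality. The second expression in \eqref{e:Gamma} therefore gives
\begin{equation}\label{e:pos}
\zeta_tN\kappa_s(O)\le\E\big\langle\Gamma_t(O)-\zeta_tO_s,\,W\big\rangle .
\end{equation}

Let $\theta(i)$ be the signs attached to $O$ and $t$ in Step 2. Order the sites, let $\cG_i$ be generated by $\cF_s$ and $(\theta(j))_{j<i}$, and put $\bar\theta(i)=\E[\theta(i)|\cG_i]$. The vector $W$ depends on none of these signs. Moreover $\cG_i\subset\cF_t$ and $\E[\Gamma_t(O)|\cF_t]=\zeta_tO_t$. Thus \eqref{e:theta} gives
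\[
\big|\gamma^{-1}\E[\theta(i)W(i)]-\E[\Gamma_t(O(i))W(i)]\big|\le k^{-2},\qquad
\big|\gamma^{-1}\bar\theta(i)-\zeta_t\E[O_t(i)|\cG_i]\big|\le k^{-2}.
\]
It follows that the right side of \eqref{e:pos} is at most
\[
\gamma^{-1}\E\langle\theta-\bar\theta,W\rangle+\zeta_tN\|O_t-O_s\|+2Nk^{-2}.
\]
Given $\cF_s$, the variables $\theta(i)-\bar\theta(i)$ are martingale differences, and $W$ lies in the fixed set $z\cN$. The Azuma--Hoeffding and maximal inequalities give $\E\langle\theta-\bar\theta,W\rangle\le N\sqrt{2\eta}$. Since $t\le l$, \eqref{e:est} gives $\|O_t-O_s\|\le\|Y_t-Y_s\|+2/k$. Dividing by $\zeta_tN\ge N/k$, we find
\[
\kappa_s(O)\le\|Y_t-Y_s\|+4/k+k\gamma^{-1}\sqrt{2\eta}.
\]
The last term is at most $1/k$ for small $\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{p:conc}}
Fix $x\in\{x^+,x^-\}$ and a \emph{shape}, meaning a tree with its levels erased. There are finitely many shapes with $r$ leaves. Give the internal nodes independent uniform levels in $\{1,\dots,k-1\}$, and let $s$ be one more such variable. Write $\Av$ for the average over these choices, counting $0$ when the levels do not define a tree. Since $a_{l,p}\le1/k$, the $a$-weighted sum of a nonnegative quantity over trees of the given shape is at most its average.

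For a tree $\tau$ of level $l$, put $U^\tau=\E_\tau[x^\tau|\cF_l]$. Here and below, $\cF_u$ for $u\le l$ refers to the coordinates shared by all paths. We prove by induction on the shape that there are $Y^\tau\in\cE_l$ such that
\begin{equation}\label{e:ind}
\Av\|U^\tau-Y^\tau\|+\Av\kappa_0(x^\tau)+\Av\big[\mathbf 1_{s<l}\,\kappa_s(x^\tau)\big]\le C_rk^{-1/2}.
\end{equation}
We use the orthogonality of martingale increments in the following form. For any random vector $Y$ in $[-1,1]^V$, with $Y_u=Y$ for $u>k$,
\begin{equation}\label{e:energy}
\frac1{k-1}\sum_{u=1}^{k-1}\|Y_{u+j}-Y_u\|\le\Big(\frac j{k-1}\Big)^{1/2}.
\end{equation}

For a leaf take $Y^\tau=x$. Then \eqref{e:ind} follows from Lemma~\ref{l:kappa} and \eqref{e:energy}.

Let $\tau=(l;\tau_1,\dots,\tau_p)$ and write $Y^j=Y^{\tau_j}$. With probability at most $p^2/(k-1)$, some $\tau_j$ has its level in $(l,l+p]$. In that case put $Y^\tau=1$. Otherwise define
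\[
Z^{p+1}=1,\qquad Z^j=\big(Y^j_{l+j}\,Z^{j+1}\big)_{l+j-1}\in\cE_{l+j-1},\qquad Y^\tau=Z^1 .
\]
Conditional expectation contracts $\|\cdot\|$, so downward induction on $j$ gives
\[
\Big\|Y^\tau-\prod_jY^j_l\Big\|\le\sum_j\|Y^j_{l+j}-Y^j_l\|.
\]
On the other hand $U^\tau=\prod_j(U^{\tau_j})_l$, and hence
\[
\|U^\tau-Y^\tau\|\le\sum_j\|U^{\tau_j}-Y^j\|+\sum_j\|Y^j_{l+j}-Y^j_l\|.
\]
The level $l$ is independent of the levels within the $\tau_j$. So the induction hypothesis and \eqref{e:energy} bound the first term in \eqref{e:ind}.

Next, given $\cF_l$, the vectors $x^{\tau_j}$ are independent, and their product is $x^\tau$. We can therefore write $x^\tau-U^\tau$ as a sum of $p$ terms, the $j$-th being $x^{\tau_j}-(x^{\tau_j})_l$ times a conditionally independent vector in $[-1,1]^V$. The maximum over $z$ in the definition of $\kappa_l$ absorbs this vector. Thus, for $0\le u<l$,
\[
\kappa_u(x^\tau)\le\sum_j\kappa_l(x^{\tau_j})+\kappa_u(U^\tau)
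\le\sum_j\kappa_l(x^{\tau_j})+2\|U^\tau-Y^\tau\|+\kappa_u(Y^\tau).
\]
Take $u=0$ and $u=s$, and average. The first term is controlled by the induction hypothesis, with $l$ in the role of $s$. The second was just bounded. The third is controlled by Lemma~\ref{l:kappa} and \eqref{e:energy}. This proves \eqref{e:ind}.

Finally, the paths indexed by a nonempty set $S$ of leaves have the law associated with the subtree that they span, whose branching levels are among those of $\tau$. Apply \eqref{e:ind} to this subtree, for $x^+$ and for $x^-$, and pass from $\|\cdot\|_*$ to $\|\cdot\|_\square$ by Lemma~\ref{l:net}. Summing over $S$ and over shapes completes the proof. \qed

\section{Homology of Random Complexes}\label{s:hom}

We need two published results. First, for $K=d+1\ge3$ and $c'<c_d^*$, a uniformly random $K$-XORSAT system with $N$ variables and $(1+o(1))c'N/K$ equations is satisfiable with high probability \cite{PS}. (The threshold there equals $c_d^*/K$.) Second, call a nonempty set of $d$-faces a \emph{core} if no $(d-1)$-face lies in exactly one of them. For each $c'>0$ there is $\gamma>0$ such that, with high probability, every minimal core in $Y_d(n,c'/n)$ is the boundary of a $(d+1)$-simplex or has at least $\gamma n^d$ faces \cite[Theorem 4.1]{ALLM}.

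\begin{proof}[Proof of Corollary \ref{c:hom}]
Fix $c'\in(c,c_d^*)$ and let $Y=Y_d(n,c'/n)$. Consider the host whose vertices are the $N=\binom nd$ faces of dimension $d-1$, and whose edges are the boundaries of the $d$-faces. It has even arity $K=d+1$, degree $n-d$, and $\delta=1/(n-d)$. Let $J$ be a uniform sign with probability $c'/n$, and $0$ otherwise.

By Theorem~\ref{t:main}, the limiting ground state energy is that of the complete hypergraph, where with high probability all couplings can be satisfied. So, with high probability, a uniform $\mathbb F_2$-valued function on the $d$-faces of $Y$ lies within Hamming distance $o(N)$ of a coboundary. By the volume bound for Hamming balls, the coboundaries have codimension $o(N)$. That is, $Y$ has $2^{o(n^d)}$ cycles of dimension $d$.

A first moment bound shows that, with high probability, $Y$ contains at most $\log n$ boundaries of $(d+1)$-simplices, and no two of them share a $d$-face. Mark one face in each. By adding these boundaries to a cycle we can remove all its marked faces. What remains is either empty or a core containing no simplex boundary. Hence every cycle outside the span of the boundaries has at least $\gamma n^d/2$ faces.

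Now keep each $d$-face with probability $c/c'$, which produces $Y_d(n,c/n)$. The expected number of such large cycles that survive is at most $2^{o(n^d)}(c/c')^{\gamma n^d/2}$, which tends to $0$. Every other surviving cycle is a disjoint union of surviving simplex boundaries.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, \emph{Phys. Rev. B} 68 (2003).
\bibitem{ALLM} L. Aronshtam, N. Linial, T. {\L}uczak and R. Meshulam, Collapsibility and vanishing of top homology in random simplicial complexes, \emph{Discrete Comput. Geom.} 49 (2013).
\bibitem{BGT} M. Bayati, D. Gamarnik and P. Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs, \emph{Ann. Probab.} 41 (2013).
\bibitem{CD} S. Chatterjee and A. Dembo, Nonlinear large deviations, \emph{Adv. Math.} 299 (2016).
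\bibitem{CIM} H.-B. Chen, V. Issa and J.-C. Mourrat, Free energy of non-convex multi-species spin glasses with centered Ising spins, arXiv:2606.16636.
\bibitem{CKS} W.-K. Chen, H. Kim and A. Sen, Some rigorous results on the L\'evy spin glass model, arXiv:2303.06084.
\bibitem{CB} P. Cizeau and J.-P. Bouchaud, Mean field theory of dilute spin-glasses with power-law interactions, \emph{J. Phys. A} 26 (1993).
\bibitem{EA1} \emph{The Edwards--Anderson model in large dimension}, arXiv:2612.39737.
\bibitem{EA2} \emph{The local overlap law for the Edwards--Anderson model in high dimension}, arXiv:2612.47098.
\bibitem{FT1} S. Franz and F. L. Toninelli, The Kac limit for finite-range spin glasses, \emph{Phys. Rev. Lett.} 92 (2004).
\bibitem{FT2} S. Franz and F. L. Toninelli, The Kac limit for diluted spin glasses, \emph{Int. J. Mod. Phys. B} 18 (2004).
\bibitem{GG} S. Ghirlanda and F. Guerra, General properties of overlap probability distributions in disordered spin systems, \emph{J. Phys. A} 31 (1998).
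\bibitem{JL} A. Jagannath and P. Lopatto, Existence of the free energy for heavy-tailed spin glasses, arXiv preprint (2022).
\bibitem{LP} N. Linial and Y. Peled, On the phase transition in random simplicial complexes, \emph{Ann. of Math.} 184 (2016).
\bibitem{Mou} J.-C. Mourrat, Nonconvex interactions in mean-field spin glass models, \emph{Probab. Math. Phys.} 2 (2021).
\bibitem{OAI} OpenAI, The M\'ezard--Parisi formula for diluted spin glasses, preprint (2026), github.com/openai/math.
\bibitem{Pan} D. Panchenko, The M\'ezard--Parisi formula, arXiv:2610.39545.
\bibitem{PS} B. Pittel and G. B. Sorkin, The satisfiability threshold for $k$-XORSAT, \emph{Combin. Probab. Comput.} 25 (2016).
\bibitem{Rue} D. Ruelle, A mathematical reformulation of Derrida's REM and GREM, \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{VB} L. Viana and A. J. Bray, Phase diagrams for dilute spin glasses, \emph{J. Phys. C} 18 (1985).
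\end{thebibliography}}
\end{document}
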